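# Percolation of Hard Spheres in Dimensions 3, 8 and 24

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the hard-sphere model in $\mathbb R^d$, joining two spheres when the gap between them is at most $\varepsilon$. Magazinov (CMP 2018), answering a question of Bowen, Lyons, Radin and Winkler, proved that in the plane this graph percolates at high activity for every $\varepsilon>0$. This leaves the physical case $d=3$, where densest packings are far from unique and planar crossing arguments are unavailable.

In this paper we settle the question for $d=3$, and also for $d=8$ and $d=24$. For every $\varepsilon>0$ and all large activities, every Gibbs measure has an infinite cluster, and this cluster misses an arbitrarily small fraction of the spheres. The same holds in any dimension $d\ge3$ whose ground states are connected. Our main tool comes from multi-robot motion planning: the graded radial clearance of Farhana, Filtser and Goldshtein.

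## 1 Introduction

In the hard-sphere model with activity $\lambda$, centers are drawn from a Poisson process of intensity $\lambda$, conditioned so that the spheres of diameter $1$ around them do not overlap. Given $\varepsilon>0$, let $G_\varepsilon$ join two centers whose distance is at most $1+\varepsilon$. Must $G_\varepsilon$ have an infinite component when $\lambda$ is large?

Bowen, Lyons, Radin and Winkler [3] proved a statement of this kind for a specially designed planar tile, and raised the question for round particles. Aristoff [1] answered it for $d=2$ and $\varepsilon>1/2$. Magazinov [10] answered it for $d=2$ and every $\varepsilon>0$. To our knowledge, it has remained open for small $\varepsilon$ in every dimension $d\ge3$.

Notice that knowing the densest packings does not by itself answer the question. A packing of almost maximal density may consist of large, finite crystals, separated by cracks of width $2\varepsilon$.

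**Our contribution.** We prove the following.

**Theorem 1.** *Let $d\in\{3,8,24\}$ and $\varepsilon,\delta>0$. There is $\lambda_0$ such that, under every hard-sphere Gibbs measure with activity $\lambda\ge\lambda_0$, almost surely $G_\varepsilon$ has an infinite component whose complement has upper density at most $\delta$.*

The Gibbs measure need not be translation invariant. Beyond $d\ge3$, the dimension enters through a single property of densest packings (Constraint 1).

| Dimension | Gap | Reference |
|---|---|---|
| $2$ | $\varepsilon>1/2$ | [1] |
| $2$ | every $\varepsilon>0$ | [10] |
| $3,\ 8,\ 24$ | every $\varepsilon>0$ | Theorem 1 |
| any $d\ge3$ satisfying Constraint 1 | every $\varepsilon>0$ | Theorem 13 |

*Table 1: Percolation of $G_\varepsilon$ at high activity.*

### Technical ideas and overview of the paper

Farhana, Filtser and Goldshtein [6, Section 5] make room in a tight crowd of disk robots by pushing the crowd radially away from a point. A radial push of constant amplitude never decreases a distance. The amplitude can therefore be tapered to zero, with each neighboring pair giving up only a little of its separation.

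We use this idea in the contrapositive, tapering only across wide gaps. At high activity there is no room for more spheres, so the taper must fail. This yields many long chains of spheres, each with a bounded number of wide gaps (Section 3.1).

The same graded push, in parallel directions, closes these gaps. It extends a cluster in a prescribed direction while barely stretching existing edges (Section 3.2). Two nearby spheres can then be linked by steering both of their clusters into one crystalline patch (Section 3.3). We perform such links at random without changing the Gibbs law (Section 3.4). In Section 4 we use them to repair the chains and merge the resulting clusters.

### More related work

Adding sparse random connections is the classical *sprinkling* method. The merging argument in Section 4.2 follows the idea of Benjamini and Tassion [2]. Local repairs of nearly optimal packings also appear in Magazinov's proof [10], and configuration-dependent translations of hard disks appear in the work of Richthammer [11]. Our inputs from sphere packing are the theorems of Hales [7], Viazovska [12], and Cohn, Kumar, Miller, Radchenko and Viazovska [5].

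## 2 Preliminaries

A **packing** is a set $X\subset\mathbb R^d$ of **centers** at pairwise distances at least $1$. The open ball $B(a,R)$ contains at most $(2R+1)^d$ centers. The **gap** of a pair $x,y$ is $|x-y|-1$. A pair with gap at most $t$ is a **$t$-edge**. These edges form the graph $G_t(X)$, whose components are **clusters**. Points of $\mathbb Z^d$ are **sites**. A center keeps its identity when it is moved.

Fix the centers outside a ball $\Lambda$, called the **boundary condition**. Let $\Omega_n\subset\Lambda^n$ be the set of tuples that complete them to a packing. The **Gibbs law in $\Lambda$** has density $\lambda^n/(n!\,Z)$ on $\Omega_n$, where
$$Z=\sum_n\lambda^n\operatorname{vol}(\Omega_n)/n!.$$
Under a **Gibbs measure**, this is the conditional law inside every ball.

**Ground states.** Density means number of centers per unit volume, and $\rho_*$ is the maximal density of a packing. A **ground state** is a translation-invariant random packing of intensity $\rho_*$.

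**Constraint 1.** *For every ground state $X$ and every $t>0$, the graph $G_t(X)$ is almost surely connected.*

**Lemma 2.** *Constraint 1 holds for $d\in\{3,8,24\}$.*

Fix $\tau\le\min\{1/4,\varepsilon/2\}$ with $1/\tau$ a positive integer. A site $a$ is **$(s,s')$-ordered** if the centers in $B(a,s)$ lie in one cluster of $G_\tau(X\cap B(a,s'))$.

**Lemma 3.** *Assume Constraint 1. For all $s,\alpha>0$ there are $s',\sigma,R_0>0$ with the following property. If a ball $B$ of radius $R\ge R_0$ contains at least $(\rho_*-\sigma)\operatorname{vol}B$ centers of a packing, then all but at most $\alpha R^d$ sites of $B$ are $(s,s')$-ordered.*

Both proofs are deferred to Appendix A. In Sections 2–4 we assume $d\ge3$ and Constraint 1.

**The parameters.** Set
$$K=4/\tau,\qquad \theta=\tau/(K+1),\qquad k=6/\tau.$$
Choose $\eta\le\theta/(4k)$ such that $1/\eta$ is an integer larger than $2\cdot7^d$, and set
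$$H=3/\eta,\qquad s_0=40H/\eta,\qquad s_{j+1}=128s_j/\eta.$$

Let $\mathcal E$ be a finite $(\eta/16)$-net of the unit sphere. A **basic vector** has the form $m\eta e$, with $e\in\mathcal E$ and $m\in\{0,\dots,H\}$. Let $\Sigma$ be the finite set of sums of at most $2k+1$ basic vectors. Its elements have length at most $\Delta=3(2k+1)$.

The letters $c,C$ denote positive constants that depend only on $d$ and $\tau$. Three further parameters are chosen in Section 4.3, in this order: a small clearance $\gamma<\eta^2/3$, a large radius $r$, and $\lambda$. We work in $\Lambda=B(0,12r)$.

### Radial pushes and stable packings

The **radial push** with center $a$ and amplitude $h\ge0$ is
$$\psi_{a,h}(x)=x+h\,u_x,\qquad u_x=\frac{x-a}{|x-a|},\qquad u_a=0.$$
It decreases no distance (compare [6]), because for $x,y\neq a$
$$(x-y)\cdot(u_x-u_y)=(|x-a|+|y-a|)(1-u_x\cdot u_y)\ge0.$$
Consequently,
$$|\psi_{a,h}(x)-\psi_{a,h'}(y)|\ge|x-y|-|h-h'|.\tag{1}$$

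Let $\Psi$ consist of the translations by vectors in $\Sigma$ and the maps $\psi_{a,h}$ with $a\in\mathbb Z^d\cap\Lambda$ and $h\in\{\tau,2\tau,\dots,4\}$. An **improvement** of $X$ produces a packing in three steps:

1. Delete some number $\ell\ge0$ of centers in $\Lambda$.
2. Move each other center in $\Lambda$ to a point of $\Lambda$, by its own map from $\Psi$.
3. Insert more than $\ell$ new centers. Each must be farther than $1+\gamma$ from all other centers, and farther than $1$ from $\mathbb R^d\setminus\Lambda$.

A packing with no improvement is **stable**.

**Lemma 4.** *For fixed $\gamma$ and $r$, the probability that $X$ is not stable is $O(1/\lambda)$, uniformly in the boundary condition.*

*Proof.* Let $\lambda\ge1$. Round the inserted centers to a fixed fine grid, with error at most $\gamma/8$. The *pattern* of an improvement records the original number $n$ of centers, the deleted indices, the maps used and the $m>\ell$ rounded points. There are finitely many patterns.

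Fix one. Let $E\subset\Omega_n$ be the set of tuples admitting it, and let $E'$ be its projection to the undeleted coordinates. Then $\operatorname{vol}E\le(\operatorname{vol}\Lambda)^\ell\operatorname{vol}E'$.

The product of the maps decreases no distance, and hence no volume. Each new center may be placed anywhere within $\gamma/8$ of its grid point. Thus $\operatorname{vol}E=O(\operatorname{vol}\Omega_{n'})$, where $n'=n-\ell+m>n$. Since $n'$ is bounded, $\lambda^n\operatorname{vol}E=O(Z/\lambda)$. Sum over the patterns. ∎

**Lemma 5.** *For all $s,\alpha>0$ there are $s',R_0,\gamma_0>0$ such that the following holds when $\gamma\le\gamma_0$ and $X$ is stable. Every ball $B\subset\Lambda$ of radius $R\ge R_0$ contains at least $\frac12\rho_*\operatorname{vol}B$ centers, and all but at most $\alpha R^d$ of its sites are $(s,s')$-ordered.*

*Proof.* Dilate a densest packing by $1+2\gamma$. Some translate of it has at least $\rho_*(1+2\gamma)^{-d}\operatorname{vol}B(0,R-2)$ points in the ball of radius $R-2$ concentric with $B$. These points could replace $X\cap B$, so by stability $X\cap B$ is at least as large. Apply Lemma 3. ∎

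## 3 Moving Spheres in a Stable Packing

We first find long chains that fall short of being paths of $G_\tau$ in only a few places. We then show how to repair any one such place, and finally how to make repairs at random.

### 3.1 Existence of chains with few breaks

A **chain** is a sequence of centers with consecutive distances at most $5$. A step of a chain is a **break** if its gap exceeds $\tau$.

**Theorem 6.** *Let $X$ be stable, let $a$ be a site in $B(0,5r)$, and let $1\le L\le r$. Let $F\subset X\cap\Lambda$ have at most $cL^{d-1}$ elements. Then $X\setminus F$ contains a chain with fewer than $K$ breaks from $B(a,L+4)$ to the complement of $B(0,9r)$.*

*Proof.* Assume by contradiction that there is no such chain. Delete $F$. Let $b(x)$ be the least number of breaks on a chain in $X\setminus F$ from $B(a,L+4)$ to $x$, or $\infty$ if there is none.

Keep the centers in $B(a,L)$ fixed. Push every other center $x$ radially from $a$ with amplitude
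$$f(x)=\max\{0,\,4-\tau b(x)\}.$$
By assumption, only centers in $B(0,9r)$ move.

We check that the result is a packing. Let $x,y\notin B(a,L)$. There are three cases:

1. If their gap is at most $\tau$, then $f(x)=f(y)$.
2. If their gap lies in $(\tau,4]$, then $|f(x)-f(y)|\le\tau$.
3. If their gap exceeds $4$, then $|f(x)-f(y)|\le4$.

In each case (1) shows that they do not overlap. If instead $y\in B(a,L)$, then $|y-a|<|x-a|$, so pushing $x$ only takes it farther from $y$.

The shell $L\le|z-a|<L+4$ now contains no center. For small enough $c$, the sphere of radius $L+2$ around $a$ holds more than $cL^{d-1}$ points at mutual distances at least $2$. Inserting them gives an improvement, a contradiction. ∎

### 3.2 Pushing a single sphere

We now push in a fixed direction. A set of **protected** pairs records the connections that we wish to keep.

**Lemma 7.** *Let $Y$ be a packing obtained from a stable packing by moving centers within $\Lambda$, each by a sum of at most $2k$ basic vectors. Protect any set of pairs of length at most $2$. Let $e\in\mathcal E$, and let $x\in Y$ satisfy $B(x,2s_k)\subset\Lambda$.*

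*Then there are $j\in\{0,\dots,k-1\}$, a center $x'$, and a sequence of packings starting at $Y$, such that:*

1. *Only centers of $Y\cap B(x,s_j)$ move. There are fewer than $H$ steps, and in each step every center moves by $0$ or $\eta e$.*
2. *In the end, the length of every protected pair has changed by at most $\eta$.*
3. *In the end, a path joins $x$ to $x'$ using protected pairs and $\tau$-edges. Its vertices come from $Y\cap B(x,2s_k)$.*
4. *The center $x'$ does not move. In $Y$, the distance $\ell=|x'-x|$ satisfies $s_{j+1}\le\ell\le2s_k$, and $(x'-x)\cdot e\ge\eta\ell/8$.*

We call $j$ the **type** of the push.

*Proof.* For distinct $p,q\in Y$, let $w(p,q)$ be the supremum of the integers $n\ge0$ such that
$$|p+m\eta e-q|\ge1\qquad\text{for }m=0,\dots,n.$$
If the pair is protected, replace this value by its minimum with $1$. Let $b(p)$ be the directed shortest-path distance from $x$ to $p$ under these weights.

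For an integer $h\ge0$, obtain $Y^h$ by moving each $p$ by $u_h(p)\eta e$, where
$$u_h(p)=\max\{0,h-b(p)\}.$$
We have $u_h(p)-u_h(q)\le w(p,q)$. So $Y^h$ is a packing, and protected lengths change by at most $\eta$.

**The push cannot stay local.** We claim that some $p\notin B(x,s_k)$ has $b(p)<H$. Assume otherwise. Move the centers with $p\cdot e\ge x\cdot e$ as in $Y^H$, and leave the others fixed. This gives a packing, since moving a center in direction $e$ takes it away from all lower centers. In this packing $x$ has moved by $3e$.

Consider the points $z_m=x+m\eta e$ for $0\le m\le H$. Let $q\ne x$ be a center, with new position $q'$. We check that $|z_m-q'|\ge1$. This is clear if $q\cdot e<x\cdot e$. Otherwise,
$$|z_m-q'|=|x+(m-u_H(q))\eta e-q|.$$
If $m\ge u_H(q)$, the bound follows from $m-u_H(q)\le w(x,q)$. If $m<u_H(q)$, it follows from $q\cdot e\ge x\cdot e$.

The function $m\mapsto|z_m-q'|^2$ is quadratic with leading coefficient $\eta^2$. If it were below $1+\eta^2$ at two nonconsecutive integers of $[0,H]$, it would be below $1$ at an integer between them. So each $q'$ is closer than $\sqrt{1+\eta^2}$ to at most two points $z_m$.

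For $m\le1/\eta$, only the at most $7^d$ centers in $B(x,3)$ can be this close. Since $1/\eta>2\cdot7^d$, one of these $z_m$ is at distance at least $\sqrt{1+\eta^2}>1+\gamma$ from every center. Inserting it improves the original stable packing. This proves the claim.

**Choosing the scale.** Put $h_j=\min\{b(p):p\notin B(x,s_j)\}$. Then $0\le h_0\le\dots\le h_k<H$, so some $j<k$ satisfies
$$h_{j+1}-h_j\le H/k=\tau/(2\eta).$$
The sequence $Y^0,\dots,Y^{h_j}$ satisfies items 1 and 2.

Take a path of weight $h_{j+1}$ from $x$ to the complement of $B(x,s_{j+1})$. Stop it at its first vertex $x'$ outside this ball. Each edge $(p,q)$ of the path has $b(q)-b(p)=w(p,q)$. If the edge is unprotected or has weight zero, then
$$|p+(w(p,q)+1)\eta e-q|<1.\tag{2}$$
Thus all edges have length at most $4$, and $\ell\le s_{j+1}+4<2s_k$.

Along the path we also have
$$u_{h_j}(p)-u_{h_j}(q)\ge w(p,q)-\tau/(2\eta).$$
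By (2), each unprotected edge has gap at most $\tau/2+\eta\le\tau$ in $Y^{h_j}$. This proves item 3.

For an edge of weight zero, (2) and $|p-q|\ge1$ give $|p-q|<2$ and $(q-p)\cdot e>\eta/2$. Hence $(q-p)\cdot e\ge\frac\eta4|q-p|$. Fewer than $H$ edges have positive weight, so
$$(x'-x)\cdot e\ge\tfrac\eta4(\ell-4H)-4H\ge\tfrac\eta8\ell,$$
where we used $\ell\ge40H/\eta$. This proves item 4. ∎

### 3.3 Dealing with a break

**Theorem 8.** *There is a constant $C_0\ge d+3$ such that the following holds for all small enough $\gamma$. Let $t\in[\tau,2\tau]$, $D\ge1$ and $R=C_0D\le r$. Let $X$ be stable, and let $x,y\in X$ satisfy $x\in B(0,10r)$ and $|x-y|\le D$. Put $W=B(z,R)$, where $z$ is a site nearest to $x$.*

*Then there are packings $X=X^0,\dots,X^m$ such that:*

1. *At most $R$ centers ever move. They start and stay in $W$, and their displacements from $X$ always lie in $\Sigma$.*
2. *In each step every center moves by at most $\eta$.*
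3. *Every $t$-edge of $X$ is a $(t+\theta)$-edge of $X^m$.*
4. *The centers $x$ and $y$ are connected in $G_{t+\theta}(X^m\cap W)$.*

*Proof.* Put $s_*=32s_k/\eta$. By Lemma 5, for some constant $s'$ there is an $(s_*+\Delta,s')$-ordered site $a$ within distance $C$ of $x$. Protect all $t$-edges of $X$.

We *steer* $x$ toward $a$, starting with $x$ as the *tip*. While the tip is at distance $A\ge s_*$ from $a$, choose $e\in\mathcal E$ within $\eta/16$ of the direction from the tip to $a$. Apply Lemma 7 at the tip, protect the edges of the resulting path, and make $x'$ the new tip.

By item 4 of Lemma 7, the vector from the old tip to the new one has component at least $\eta\ell/16$ toward $a$. Also $\ell\le\eta A/16$. So the new distance $A'$ satisfies
$$A'^2\le A^2-\eta A\ell/8+\ell^2\le A^2-\eta A\ell/16.$$
A push of type $j$ therefore gives
$$A'\le A-\eta\ell/32\le A-4s_j.\tag{3}$$
In particular, steering stops after at most $CD$ pushes. We then steer $y$ in the same way.

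We claim that, during one steering, each center is moved by at most one push of each type. Consider a first violation, of type $j$. Before it, the center has moved by at most $3k$ in this steering. The two tips, at the starts of their pushes, are therefore at distance at most $2s_j+3k<4s_j$. This contradicts (3).

Hence each center is moved by at most $2k$ pushes in total. A pair has gap at most $t$ when it becomes protected. Afterwards it lengthens by at most $4k\eta\le\theta$, so its length stays at most $2$. By induction, these bounds justify every application of Lemma 7. They also prove item 3.

Both final tips were originally in $B(a,s_*+\Delta)$. They are thus joined by $\tau$-edges of $X\cap B(a,s')$, all of which are protected. So a protected path joins $x$ to $y$.

This path and all the pushes stay within distance $CD$ of $x$, and each push moves at most $C$ centers. The remaining items follow for large $C_0$. ∎

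### 3.4 Making repairs at random

Undoing a repair in one step may destroy an edge. We will therefore make a repair in one jump, and undo it in many small steps.

**Theorem 9.** *Let $t,D,R$ be as in Theorem 8. There is a random operation $X\mapsto X'$ that moves centers within $\Lambda$, each by at most $\Delta$, and has the following properties.*

1. *It preserves the Gibbs law in $\Lambda$, for every activity and boundary condition.*
2. *Every $t$-edge of $X$ is a $(t+\theta)$-edge of $X'$.*
3. *Given a stable $X$ and centers $x,y$ as in Theorem 8, there is an event $E(x,y)$ on which $x$ and $y$ are connected in $G_{t+\theta}(X'\cap\Lambda)$. Its probability is at least $\exp(-CD\log 2D)$.*
4. *The operation uses independent random variables attached to the sites. Given $X$, the event $E(x,y)$ depends only on those in $B(x,4R)$.*

We call this operation a **sprinkling** of level $t$ and range $D$.

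*Proof.* First consider one ball $W=B(z,R)\subset\Lambda$. Fix the centers outside $W$ and the number $n$ inside, and label the latter at random. Their vector of positions $\omega$ is uniform on the set $\Omega\subset W^n$ of feasible vectors.

Let $V$ be the set of vectors in $\Sigma^n$ with at most $R$ nonzero entries. Then
$$|V|\le(1+n|\Sigma|)^R\le\exp(CD\log2D).$$

Call $v\in V\setminus\{0\}$ *admissible at* $\omega$ if two conditions hold:

- Passing from $\omega$ to $\omega+v$ turns every $t$-edge into a $(t+\theta)$-edge, including edges to outside centers.
- There are distinct $0=v_0,v_1,\dots,v_m=v$ in $V$, with all $\omega+v_i\in\Omega$, such that consecutive vectors differ by at most $\eta$ in each entry.

For each admissible pair $(\omega,v)$, take the first such sequence in a fixed order, and form the directed cycle
$$\omega\to\omega+v_m\to\omega+v_{m-1}\to\dots\to\omega+v_0=\omega.$$
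Every arc satisfies item 2: the first by admissibility, and the others because $2\eta\le\theta$.

A state lies on at most $|V|^2$ cycles, since such a cycle is determined by $v$ and $v_i$. From the current state, follow the outgoing arc of each cycle through it with probability $1/(2|V|^2)$. With the remaining probability, stay.

Every state has equally many incoming and outgoing arcs. So the transition probabilities into each state sum to $1$. All transitions are translations by vectors from a finite set, and hence the uniform law on $\Omega$ is preserved. Moreover, each admissible displacement, and also the zero displacement, has probability at least $1/(2|V|^2)$.

Now let $M$ be the number of sites in $B(0,3R)$. Activate each site independently with probability $1/M$. Select a site $z$ if $B(z,R)\subset\Lambda$ and $z$ is the only active site in $B(z,3R)$. Apply the transition above, independently, in the ball around each selected site.

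These balls are at distance at least $R>2$ from each other. So the transitions do not interact, and no $t$-edge meets two balls. This proves items 1 and 2.

Let $E(x,y)$ be the event that the site $z$ of Theorem 8 is selected and its transition makes the displacement from $X^0$ to $X^m$. This displacement is zero or admissible, as we may erase loops from the sequence. Selection has probability at least $1/(3M)$. Items 3 and 4 follow. ∎

## 4 The Infinite Cluster

Fix a boundary condition and let $X_0$ have the Gibbs law in $\Lambda$. Set
$$t_i=\tau+i\theta,\qquad D_0=5+2K\Delta,\qquad L_1=(\log r)^{2/3}.$$
For $1\le i\le K$, obtain $X_i$ from $X_{i-1}$ by a sprinkling of level $t_{i-1}$ and range $D_0$. Obtain $X_{K+1}$ by one more sprinkling, of level $t_K$ and range $4L_1$.

All the $X_i$ have the same law, and $t_{K+1}=2\tau\le\varepsilon$. Let $\mathcal S$ be the event that they are all stable.

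### 4.1 Repairing a chain

A cluster of $G_{t_K}(X_K\cap\Lambda)$ is **long** if it has a center outside $B(0,8r)$.

**Lemma 10.** *Let $a$ be a site in $B(0,5r)$ and let $1\le L\le r$. The probability that $\mathcal S$ holds, but no center of $X_0\cap B(a,L+4)$ ends in a long cluster, is at most $\exp(-cL^{d-1})$.*

*Proof.* Condition on a stable $X_0$. Apply Theorem 6 repeatedly, stopping each chain when it leaves $B(0,9r)$. Each time, let $F$ consist of the centers within distance $8C_0D_0+2K\Delta$ of an endpoint of a break of an earlier chain. Each chain adds at most $C$ centers to $F$. We thus obtain $n\ge cL^{d-1}$ chains.

Say that a chain *survives* sprinkling $i$ if it has fewer than $i$ breaks, or if $E(x,y)$ occurs for its $i$th break $(x,y)$.

Centers drift by at most $K\Delta$. So the endpoints of a break stay within distance $D_0$ of each other, and breaks of different chains stay at least $8C_0D_0$ apart. Given the past, with $X_{i-1}$ stable, the chains therefore survive independently. Each does so with probability at least a constant $p>0$.

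Hence the probability that $\mathcal S$ holds and no chain survives all $K$ sprinklings is at most $(1-p^K)^n$. A chain that survives them all lies in one cluster, by items 2 and 3 of Theorem 9. That cluster is long. ∎

Since $d\ge3$, we have $L_1^{d-1}\ge(\log r)^{4/3}$. Take a union bound over the sites. Except with probability $o(1)$ as $r\to\infty$, the event $\mathcal S$ implies
$$\text{every point of }B(0,4r)\text{ is within distance }2L_1\text{ of a long cluster.}\tag{4}$$

### 4.2 Merging the long clusters

**Lemma 11.** *Condition on a stable $X_K$ satisfying (4). With probability $1-o(1)$, uniformly in $X_K$, all long clusters meeting $B(0,3r)$ end in one cluster of $G_{2\tau}(X_{K+1}\cap\Lambda)$.*

*Proof.* All positions refer to $X_K$. Put $R=4C_0L_1$. Since $L_1\log L_1=o(\log r)$, each event $E(x,y)$ of the last sprinkling has probability at least $r^{-o(1)}$.

Let $T=\lceil d\log_2(24r+1)\rceil$ and $r_i=4r-ir/T$. We group the long clusters into classes, starting from singletons, in rounds $i=1,\dots,T$. If at most one class meets $B(0,r_i)$, round $i$ does nothing.

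Otherwise, choose $r^{1-o(1)}$ spheres around $0$ with radii in $(r_i,r_{i-1})$. Keep these radii at least $10R$ from each other and from both endpoints.

Consider one such sphere $S$ and a class $U$ meeting $B(0,r_i)$. The points of $S$ within $2L_1$ of $U$ form a closed set. So do the points of $S$ within $2L_1$ of some other class. Both sets are nonempty, because $U$ and another class cross the shell. By (4), they cover $S$.

Since $S$ is connected, the two sets intersect. So there are $x\in U$ and $y$ in another class, both within $2L_1$ of one point of $S$. Choose such a pair for every $U$ and $S$, and merge the two classes whenever $E(x,y)$ occurs.

For fixed $U$, these events use disjoint sets of sites, none of which was used in an earlier round. Hence $U$ fails to merge with probability at most $\exp(-r^{1-o(1)})$. By a union bound, with probability $1-o(1)$ no class fails in any round.

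Let $N_i$ count the classes meeting $B(0,r_i)$ after round $i$. Each merger in that round joins two classes meeting $B(0,r_{i-1})$. If there is no failure, then
$$N_i\le\max\{1,N_{i-1}/2\}.$$
As $N_0\le2^T$, we get $N_T\le1$. Each class is connected in $G_{2\tau}(X_{K+1}\cap\Lambda)$, by Theorem 9. ∎

### 4.3 From one ball to the whole space

Call the origin **$\alpha$-good** if both of the following hold:

- The ball $B(0,r/2)$ contains more than $2\alpha r^d$ centers.
- One cluster of $G_\varepsilon(X\cap\Lambda)$ contains all but at most $\alpha r^d$ of the centers in $B(0,r)$.

Define goodness at other points by translation.

**Lemma 12.** *For every small $\alpha>0$ there are $r\ge d$ and $\lambda_0$ such that, for all $\lambda\ge\lambda_0$ and all boundary conditions, the origin is $\alpha$-good with probability at least $1-\alpha$.*

*Proof.* Let $L_0\ge\sqrt d$ and $\alpha'>0$. Apply Lemma 5 with $s=L_0+4$ and accuracy $\alpha'$.

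Consider a center of $X_0\cap B(0,2r)$ and its nearest site $a$. The center ends in a long cluster if $a$ is ordered and some center of $X_0\cap B(a,L_0+4)$ does so. Let $N$ count the centers of $X_0\cap B(0,2r)$ that do not end in long clusters. For small $\gamma$ and large $r$, Lemmas 5 and 10 give
$$\mathbb E[N\mathbf 1_{\mathcal S}]\le Cr^d\bigl(\alpha'+\exp(-cL_0^{d-1})\bigr).$$

We now fix the parameters.

1. Choose $L_0$ and $\alpha'$ so that this bound is at most $\alpha^2r^d/4$.
2. Choose $\gamma$ small enough for this use of Lemma 5 and for Theorem 8.
3. Choose $r$ large enough for all the preceding arguments, with the error probabilities in (4) and Lemma 11 each at most $\alpha/4$.
4. Use Lemma 4 to choose $\lambda_0$ so that $\Pr(\mathcal S)\ge1-\alpha/4$.

By Markov's inequality and a union bound, with probability at least $1-\alpha$ the event $\mathcal S$ holds, $N\le\alpha r^d$, and the conclusion of Lemma 11 holds.

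Each center of $X_{K+1}\cap B(0,r)$ stayed in $B(0,2r)$ throughout. So $X_{K+1}$ satisfies the second condition of goodness. The first follows from Lemma 5 when $\alpha$ is small. Finally, $X_{K+1}$ has the Gibbs law. ∎

Together with Lemma 2, the next theorem proves Theorem 1.

**Theorem 13.** *The conclusion of Theorem 1 holds in every dimension $d\ge3$ that satisfies Constraint 1.*

*Proof.* Consider the lattice $(r/d)\mathbb Z^d$. By Lemma 12, each lattice point is good with conditional probability at least $1-\alpha$, given the states of all lattice points at distance at least $24r$. In lattice units, this range depends only on $d$.

By the theorem of Liggett, Schonmann and Stacey [9], such a field stochastically dominates independent site percolation with a parameter that tends to $1$ as $\alpha\to0$. So, almost surely, some infinite connected set $I$ of good points omits an upper fraction at most $\beta(\alpha)$ of the lattice, where $\beta(\alpha)\to0$.

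If $a,a'\in I$ are adjacent, then $B(a,r/2)\subset B(a,r)\cap B(a',r)$. This ball has more than $2\alpha r^d$ centers, and each of the two large clusters misses at most $\alpha r^d$ of them. So the two clusters intersect. Hence all the large clusters along $I$ belong to one infinite component of $G_\varepsilon$.

The cube of side $r/d$ centered at $a$ lies in $B(a,r)$. The centers outside the infinite component therefore have upper density at most $d^d\alpha+C\beta(\alpha)$. This is at most $\delta$ for small $\alpha$. ∎

### 4.4 A remark on other dimensions

We do not know whether Constraint 1 holds in any other dimension $d\ge3$. Theorem 6 and Lemma 7 do not need it. It is used in Theorem 8, where two interpenetrating networks might otherwise be steered to the same place without meeting, and in Lemma 12. Because Lemma 3 rests on compactness, the proof gives no explicit value of $\lambda_0$.

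## Appendix A. Ground states and ordered sites

By the ergodic theorem, a ground state almost surely has a density. This density is at most $\rho_*$ and has mean $\rho_*$, so it equals $\rho_*$ almost surely. Below, $B=B(0,R)$, $V=\operatorname{vol}B$ and $N=|X\cap B|$.

**Proof of Lemma 2 for $d=3$.** A ground state is almost surely *saturated*, meaning that no center can be added. Otherwise, with positive probability, a positive fraction of the unit cubes would admit a new center. Using nonadjacent cubes, we could then exceed density $\rho_*$.

Hales [7, Section 1] assigns to each center $v$ of a saturated packing a bounded score. The score is determined by the positions of nearby centers relative to $v$. Let $g(v)\ge0$ be the maximal possible score minus the score of $v$. His theorems state that
$$N/\rho_*+c\sum_{v\in X\cap B}g(v)\le V+O(R^2),$$
and that $g(v)=0$ only if $v$ touches twelve spheres, in the face-centered cubic or hexagonal close-packed pattern.

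In a ground state the sum is therefore $o(V)$ almost surely, and hence in expectation. By translation invariance, almost surely $g(v)=0$ for every $v$.

Let $x\ne y$ be centers, and put $A=|y-x|$ and $u=(y-x)/A$. Some touching neighbor $x'$ of $x$ has $(x'-x)\cdot u>1/2$. Otherwise a thirteenth sphere could be placed at $x+u$, whereas the kissing number is $12$. Thus
$$|x'-y|^2<A^2-A+1\le A^2.$$
Only finitely many centers are within distance $A$ of $y$, so repeating this step reaches $y$. Hence $G_0(X)$ is connected. ∎

**Proof of Lemma 2 for $d=8,24$.** We adapt the uniqueness argument of Cohn and Elkies [4, Section 8] to random packings. Rescale the diameter to $r_0=\sqrt2$ or $r_0=2$, respectively, so that $\rho_*=1$.

By [12] and [5], there is a radial Schwartz function $f$ with $f(0)=\hat f(0)=1$ and $\hat f\ge0$. For $|x|\ge r_0$ it satisfies $f(x)\le0$, with equality only if $|x|^2\in2\mathbb Z$.

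Let $\mu$ be counting measure on $X\cap B$ minus Lebesgue measure on $B$. Since $\hat f\ge0$ and $f$ decays rapidly,
$$0\le\iint f(x-y)\,d\mu\,d\mu=N-\sum_{x\ne y\in X\cap B}|f(x-y)|-2N+V+o(V),$$
uniformly over packings. As $\mathbb EN=V$, the sum has expectation $o(V)$. By translation invariance, almost surely all squared distances in $X$ are even integers.

The differences of centers then have integer inner products, and they span $\mathbb R^d$. So they generate an even integral lattice $\Gamma$, whose covolume is at least $1$. The packing $X$ has density $1$ and lies in a coset of $\Gamma$. Thus $\Gamma$ is unimodular, and the unoccupied points of the coset have density zero. These points form a translation-invariant point process, so almost surely there are none.

An even unimodular lattice with minimal distance at least $r_0$ is $E_8$ or the Leech lattice, respectively. Both are generated by their minimal vectors [8]. Hence the contact graph of $X$ is connected. ∎

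**Proof of Lemma 3.** Assume by contradiction that the lemma fails for some $s,\alpha$. For each $n$, take a packing $X_n$ and a ball $B_n$ that violate it with $s'=R_0=n$ and $\sigma=1/n$. Let $U_n$ be uniform in $B_n$.

The space of packings is compact in the vague topology. Along a subsequence, $X_n-U_n$ therefore converges in law to a random packing $X$. The radii tend to infinity and the densities tend to $\rho_*$, so $X$ is a ground state.

For $m>s+1$, let $O_m$ be the event that all centers in the closed ball of radius $s+1$ around $0$ are connected inside $B(0,m)$ by edges with gap strictly less than $\tau$. This event is open. By Constraint 1, $\Pr(X\in O_m)\to1$ as $m\to\infty$.

On the other hand, with probability at least $c\alpha$, the point $U_n$ lies within $1/2$ of a site that is not $(s,n)$-ordered. For $n>m+1$, this excludes $O_m$. The portmanteau theorem gives
$$\Pr(X\in O_m)\le\liminf_n\Pr(X_n-U_n\in O_m)\le1-c\alpha$$
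for every $m$, a contradiction. ∎
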